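\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem*{st}{Straightening Theorem}
\newtheorem*{dyn}{Irreducibility of dynatomic curves}
\newtheorem*{bert}{Bertini's Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}

\def\C{\mathbb{C}}
\def\Ch{\widehat{\mathbb{C}}}
\def\F{\mathcal{F}}
\def\Q{\mathcal{Q}}
\def\P{\mathcal{P}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\la{\lambda}
\def\eps{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\title{Straightening neutral cycles,\\ and the irreducibility of $Per_n(\lambda)$}
\author{Claude}
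\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper we study the hypersurface $Per_n(\la)$ of rational maps, or of polynomials, of degree $d$ which have a cycle of period $n$ and multiplier $\la$. We prove a Straightening Theorem for cycles: a non-repelling cycle with multiplier different from $0$ and $1$ can be given any other such multiplier by a quasiconformal deformation whose dilatation does not depend on the map. We deduce that $Per_n(\la)$ is irreducible, in every degree and for every period, whenever
$$0<|\la|\leq 1,\qquad \la\neq 1 .$$
This includes all the parabolic slices $Per_n(e^{2\pi i p/q})$ with $0<p<q$.
\end{abstract}

\section{Introduction}

The \textit{slice} $Per_n(\la)$ is the set of conjugacy classes of degree $d$ rational maps having a cycle of exact period $n$ and multiplier $\la$ (see \cite{M}). For $\la \neq 1$ it is an algebraic hypersurface in moduli space, and a curve when $d=2$. Polynomials have slices too, which are curves when $d=3$. The slices with $\la$ a root of unity make up the locus of maps with a parabolic cycle. The simplest of them is the quadratic family $Per_1(1)$, formed by the maps $z+1/z+A$. It is the family to which Lomonaco \cite{Lo} straightens parabolic-like maps, and its connectedness locus is homeomorphic to the Mandelbrot set \cite{PR}.

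Parabolic-like maps need a parabolic model because no conjugacy turns a parabolic cycle into an attracting one. For the same reason the usual way of comparing two slices, by deforming the complex structure in an attracting basin (see for instance \cite{BB}), stops working when $\la$ reaches the unit circle. In this paper we replace conjugacies by \textit{equivalences}: pairs of quasiconformal homeomorphisms which satisfy $\varphi\circ f=g\circ\psi$ and agree on the cycle. We prove that a parabolic, Siegel or Cremer cycle of multiplier $\la\neq 1$ can be straightened in this sense to an attracting cycle, and back. The dilatation depends on the degree, the period and the two multipliers, but not on the map.

Our aim is to answer the first global question about the slices: are they irreducible? For $d=2$, Milnor \cite{M} showed that the slices of periods $1$ and $2$ are lines, and he described the cubic curves of period $3$. For arbitrary periods the question has been studied for $\la=0$. Arfeux and Kiwi \cite{AK} settled that case for cubic polynomials, and Ramadas \cite{R} settled it for quadratic rational maps and $n\leq 19$. For $\la\neq 0$ we know of no earlier result valid for all periods. We prove that $Per_n(\la)$ is irreducible for every $d$, every $n$ and every $\la\neq 0,1$ in the closed unit disc. We do not treat $\la=0$ or $\la=1$, and outside the disc we leave finitely many algebraic values undecided for each $d$ and $n$.

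An example shows why the dilatation has to be independent of the map. The polynomial $x(xy-1)$ has no critical point in $\C^2$, and its level sets over $c\neq0$ are irreducible. Yet its level set over $0$ has two components, because the part of the nearby level sets which joins them escapes to infinity. Epstein \cite{E1} and Levin \cite{Le2} developed the methods which show that the multiplier of a non-repelling cycle is a submersion, and Levin \cite{Le1} obtained quantitative bounds for quadratic polynomials. Our formula for the derivative of the multiplier and our mass inequality are versions of theirs. The new point is Theorem \ref{unif}, a lower bound for this derivative which is uniform over the whole moduli space, however the maps degenerate. Its proof uses limits of rescaled iterates, in the spirit of \cite{E2,De,K}. The idea of deducing irreducibility from a rational point at infinity, which we use for a generic multiplier, we take from \cite{R}.

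We first give the definitions and state the theorem. Then we treat a generic multiplier, and we compute and estimate the derivative of the multiplier. Finally we integrate this estimate to straighten cycles, and we carry irreducibility from the generic slice to the others.

\section{Preliminaries}\label{pre}

For a meromorphic quadratic differential $q$ on $\Ch$ we write $\|q\|=\int|q|$. If $W$ is a finite set with at least three points, $\Q(W)$ is the space of differentials with at most simple poles, all in $W$. Its dimension is $|W|-3$. The \textit{push-forward} $f_*q$ by a rational map $f$ is the sum of the pull-backs of $q$ by the inverse branches of $f$. Its poles are critical values of $f$ or images of poles of $q$. We have $\|f_*q\|\leq\|q\|$, and $\int \nu\, f_*q=\int q\, f^*\nu$ for Beltrami forms $\nu$. If $\chi$ is a continuous vector field such that $\bar\partial\chi$ is bounded and vanishes near the poles of $q$, Stokes' Theorem gives
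\begin{equation}\label{res}
\sum \Res (q\chi)=-\frac1\pi\int q\,\bar\partial\chi .
\end{equation}

Let $\M_w$ be the manifold of ordered $w$-tuples of distinct points of $\Ch$ beginning with $\infty,0,1$. We use the following standard facts (see \cite{Hu}).
\begin{itemize}
\item The tangent space of $\M_w$ at $W$ is the dual of $\Q(W)$. If $\varphi_t$ fixes $\infty,0,1$ and has Beltrami coefficient $t\nu+o(t)$, then the velocity of $\varphi_t(W)$ is the functional $q\mapsto\int\nu q$. The vector field $\xi=\frac{d}{dt}\varphi_t|_{t=0}$ satisfies $\bar\partial\xi=\nu$.
\item The norm dual to $\|\cdot\|$ is the \textit{Teichm\"uller norm}. It is continuous on the tangent bundle and defines a complete metric.
\item If a path $W_t$, $t\in[0,1]$, has length at most $L$, there is an isotopy $\varphi_t$ such that $\varphi_0=id$, $\varphi_t(W_0)=W_t$, and $\varphi_1$ is $e^{2L}$-quasiconformal.
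\end{itemize}

For rational maps $H_k$ of bounded degree we write $H_k\to H$ if they converge locally uniformly outside a finite set. The limit is a rational map or a constant, possibly $\infty$. Every sequence has a convergent subsequence, as one sees by taking a limit of the coefficients in projective space. If $H_k\to H$ with $H$ non-constant and $L_k\to L$, then $L_k\circ H_k\to L\circ H$ (see \cite{De}). We pass to subsequences freely, without changing notation.

We need two more results. The first is due to Bousch for $d=2$, and to Lau and Schleicher and to Morton in general; see \cite[Theorem 3.1]{GO}. For the second see \cite[Chapter II, \S6]{Sha}.

\begin{dyn}
The pairs $(c,z)\in\C^2$ such that $z$ has exact period $n$ under $z^d+c$, with multiplier different from $1$, form a smooth connected curve.
\end{dyn}

\begin{bert}
Let $\la$ be a non-constant regular function on an irreducible complex variety $Y$. If $\C(\la)$ is algebraically closed in $\C(Y)$, then all but finitely many level sets of $\la$ are non-empty and irreducible.
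\end{bert}

\begin{notation}
We set
$$\Lambda=\{\la\in\C \mid 0<|\la|\leq1,\ \la\neq1\}.$$
The letter $\F$ stands for one of two families:
\begin{itemize}
\item the rational maps of degree $d\geq2$, in which case $I=\emptyset$ and $m=2d-2$;
\item the polynomials of degree $d\geq3$, in which case $I=\{\infty\}$ and $m=d-1$.
\end{itemize}
We write $G$ for the group of M\"obius transformations fixing $I$. The moduli space $\F/G$ has dimension $m$, and slices are taken in it.
\end{notation}

\section{Definitions and statement of\\ the Straightening Theorem}\label{de}

A cycle with enough points fixes a coordinate on the sphere. This lets us work with maps instead of conjugacy classes.

\begin{defi}\textbf{(Marked maps)}
Suppose $n+|I|\geq3$. A \textit{marked map} is a map $f\in\F$ together with a point $z_0$ of exact period $n$, whose multiplier $\la(f)$ is different from $1$. We write
$$z_j=f^j(z_0),\qquad Z=\{z_0,\dots,z_{n-1}\},\qquad S=I\cup Z,$$
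and we call $W=W(f)$ the union of $S$ and the critical values of $f$. Thus $|W|\leq|S|+m$, and we say that $f$ is \textit{regular} if equality holds. The marked map is \textit{normalized} if the list $I,z_0,z_1,\dots$ begins with $\infty,0,1$.
\end{defi}

\begin{notation}
We denote by $Y$ the variety of normalized marked maps, and by $Y^\circ$ the Zariski open subset of regular ones. Their subsets on which the multiplier equals $\la$ are $Y_\la$ and $Y_\la^\circ$. The projection of $Y_\la$ to moduli space is finite-to-one, and its image is $Per_n(\la)$. This image is closed, since a limit of cycles of period $n$ and multiplier $\la\neq1$ cannot have smaller period.
\end{notation}

\begin{defi}\textbf{(Equivalence)}
Let $f,g\in\F$ have cycles $Z,Z'$ of the same period. We say that they are \textit{$K$-equivalent} if there are $K$-quasiconformal homeomorphisms $\varphi,\psi$ of $\Ch$, fixing $I$, such that
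$$\varphi\circ f=g\circ\psi,\qquad \varphi=\psi \mbox{ on } Z,\qquad \varphi(Z)=Z'.$$
\end{defi}

\subsubsection*{Examples}
The first two examples settle irreducibility for the periods with $n+|I|<3$.
\begin{enumerate}
\item Let $n=1$, and put the fixed point at $0$. The conditions $f(0)=0$ and $f'(0)=\la$ are linear in the coefficients of the numerator and the denominator of $f$. They are satisfied by $\la z+z^d$. Hence $Per_1(\la)$ is irreducible, for both families.

\item Let $n=2$ and let $\F$ be the family of rational maps. Putting the cycle at $\{0,\infty\}$ we get
$$f(z)=\frac{a_0+\dots+a_{d-1}z^{d-1}}{b_1z+\dots+b_dz^d},\qquad a_{d-1}b_1=\la\, a_0b_d .$$
For $\la\neq0,1$ this is an irreducible quadric, and it contains the degree $d$ map $(1+\la z^{d-1})/(z+z^d)$. Hence $Per_2(\la)$ is irreducible.

\item Let $d=2$ and $n=3$. As $\la\to1$, the cubic curve $Per_3(\la)$ degenerates into three lines \cite[Remark 4.3]{M}. Two of them are $Per_1(e^{\pm2\pi i/3})$, along which the cycle has collapsed to a fixed point. So the family of slices does degenerate at $\la=1$.
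\end{enumerate}

\subsubsection*{Motivations for the definition}
An equivalence is a conjugacy on the cycle only, so it is free to change a neutral multiplier. It still has enough rigidity for our purpose. It carries $W(f)$ to $W(g)$, and it preserves the branched covering. A bound on $K$ therefore keeps $g$ away from the boundary of moduli space when $f$ stays in a compact set.

\subsubsection*{Statement of the main result}

\begin{st}
\
\begin{enumerate}
\item Let $n\geq3$, or $n\geq2$ in the case of polynomials, and let $\la_0,\la_1\in\Lambda$. There is $K=K(d,n,\la_0,\la_1)$ such that every map in $\F$ with a cycle of period $n$ and multiplier $\la_0$ is $K$-equivalent to a map in $\F$ with a cycle of period $n$ and multiplier $\la_1$.
\item Moreover, for every $n\geq1$ and every $\la\in\Lambda$, the slice $Per_n(\la)$ is an irreducible hypersurface.
\end{enumerate}
\end{st}

Part $1$ is Proposition \ref{str}. Part $2$ follows from Proposition \ref{irr} and Examples 1 and 2. Both parts rest on Theorem \ref{unif}. Corollary \ref{gal} extends Part $2$ outside the unit disc.

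From now on we fix $\F$ and $n$, with $n+|I|\geq3$.

\section{The slice of a generic multiplier}\label{gen}

The first step is purely algebraic. For $d=2$ the following lemma is due to Manes \cite{Ma}.

\begin{lemma}\label{Yirr}
The variety $Y$ is smooth and irreducible, of dimension $m$.
\end{lemma}
\begin{proof}
The space of all marked maps is isomorphic to $G\times Y$. Its projection to $\F$ is a local biholomorphism, because the multiplier is not $1$. This gives smoothness and the dimension.

Let $U\subset\F$ be the Zariski open set of maps for which all fixed points of $f^n$ are simple. The preimage of $U$ is dense in $G\times Y$, and it is a finite covering of $U$. The polynomials $z^d+c$ lie in $U$ for all but finitely many $c$. By the irreducibility of dynatomic curves, the covering is connected over them. Since $U$ is connected, the whole covering is connected.
\end{proof}

\begin{prop}\label{generic}
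For all but finitely many $\la$, the variety $Y_\la$ is non-empty and irreducible.
\end{prop}
\begin{proof}
Let $\la$ be an indeterminate, and set $k=\C(\la)$.

\begin{claim}\label{formal}
There is a marked map, defined over the field of Laurent series $k((\eps))$, whose multiplier is $\la$.
\end{claim}
\begin{proof}
We look for it in the form
$$f(z)=1+\frac{(z-1-s)\,h(z)}{\eps},\qquad z_0=0,$$
where $s$ and $e$ are unknowns and
$$h(z)=z(z-e)(1+z)^{d-3}\ \mbox{ if } d\geq3,\qquad h(z)=\frac1{z(z-e)}\ \mbox{ if } d=2 .$$
If $d\geq3$, then $f$ is a polynomial, so it serves for both families. In this case $f(0)=1$ and $f'(0)=e(1+s)/\eps$, and we set $i=1$. If $d=2$, then $0\mapsto\infty\mapsto1$ and $(f^2)'(0)=e/(1+s)$, and we set $i=2$. In both cases $z_i=1$ and $i<n$.

Write $z_j=1+v_j$ for $i\leq j\leq n$, with $v_i=0$ and $v_n=-1$. These points close up into a cycle when
\begin{equation}\label{orbit}
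(v_j-s)\,h(1+v_j)=\eps\, v_{j+1},\qquad i\leq j\leq n-1 .
\end{equation}
For these $j$ we have $\eps f'(z_j)=h(1+v_j)+(v_j-s)h'(1+v_j)$. Hence the multiplier is $e\,u/\eps^{N}$, where $N=n$ if $d\geq3$ and $N=n-2$ if $d=2$. Here $u$ is a power series in the unknowns $s,v_{i+1},\dots,v_{n-1},e$, with non-zero constant term. So we add the equation
\begin{equation}\label{mult}
e\,u=\la\,\eps^N .
\end{equation}
Since $N\geq1$, the origin solves (\ref{orbit}) and (\ref{mult}) at $\eps=0$. There the linear parts of the left sides are non-zero multiples of $s$, of $v_j-s$ for $i<j<n$, and of $e$. These are independent. By the formal implicit function theorem there is a solution in $\eps\, k[[\eps]]$.

The resulting map has degree $d$, because $1+s$ is neither $0$ nor $e$. For $0<j<n$ the point $z_j$ is $\infty$ or is congruent to $1$ modulo $\eps$. So the period is exactly $n$.
\end{proof}

After normalization, the claim gives a point with values in $k((\eps))$ on the generic fibre of $\la:Y\to\C$. In particular $\la$ is non-constant. Let $k'$ be the algebraic closure of $k$ in $\C(Y)$. By Lemma \ref{Yirr} the generic fibre is a normal integral scheme over $k$, so the elements of $k'$ are regular functions on it. Evaluating them at our point embeds $k'$ in $k((\eps))$ over $k$. As $k$ is algebraically closed in $k((\eps))$, we get $k'=k$. The result follows by Bertini's Theorem.
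\end{proof}

\begin{remark}
For $d=2$ and $\eps\to0$, the second iterate of $f$ tends to $1+z^2/(z-1)$. In the coordinate $w=z-1$ this is the member $w+1/w+2$ of $Per_1(1)$. Our family is modelled on the degeneration used in \cite{R}, with the multiplier as an extra parameter.
\end{remark}

\section{The derivative of the multiplier}\label{der}

Let $f\in Y$ with $\la(f)\neq0$. We denote by $\P(f)$ the set of meromorphic quadratic differentials $Q$ such that
$$Q=\big(1+O(\zeta)\big)\frac{d\zeta^2}{\zeta^2}$$
in a local coordinate $\zeta$ centred at each $z_j$, and which have no other pole, except possibly a simple one on $I$. Since $|S|\geq3$, this set is non-empty. It is an affine space over $\Q(S)$. We write
$$\nabla q=q-f_*q .$$
The map $f$ permutes $Z$ and has no critical point on it, so the double poles cancel in $\nabla Q$. Hence $\nabla$ maps both $\P(f)$ and $\Q(S)$ into $\Q(W)$. The quantity we want to estimate is
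$$\delta(f)=\inf\{\|\nabla Q\| \mid Q\in\P(f)\}.$$

\begin{lemma}\label{def}
Let $\varphi_t$ be quasiconformal homeomorphisms fixing $\infty,0,1$, with $\varphi_0=id$. Suppose that their Beltrami coefficients depend holomorphically on $t$ and vanish on a fixed neighbourhood of $W$. Let $\psi_t$ be the quasiconformal homeomorphisms fixing $\infty,0,1$ for which $g_t=\varphi_t\circ f\circ\psi_t^{-1}$ is holomorphic. Let $\ell\in\Q(W)^*$ be the velocity of $\varphi_t(W)$ at $t=0$.
\begin{enumerate}
\item The maps $\varphi_t$ and $\psi_t$ agree to first order on $S$ if and only if $\ell$ vanishes on $\nabla\Q(S)$.
\item In this case the cycle of $g_t$ which continues $Z$ agrees with $\varphi_t(Z)$ to first order. Its multiplier $\la_t$ satisfies
$$\frac{d}{dt}\log\la_t\Big|_{t=0}=-\frac1\pi\,\ell(\nabla Q)\qquad\mbox{for every } Q\in\P(f).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ and $\eta$ be the derivatives of $\varphi_t$ and $\psi_t$ at $t=0$, and let $\nu=\bar\partial\xi$. The vector field $\chi=\xi-\eta$ vanishes at $\infty,0,1$, it is holomorphic near $S$, and $\bar\partial\chi=\nu-f^*\nu$. For $q$ in $\Q(S)$ or in $\P(f)$, formula (\ref{res}) gives
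\begin{equation}\label{pair}
\sum\Res(q\chi)=-\frac1\pi\int\nu\,(q-f_*q)=-\frac1\pi\,\ell(\nabla q).
\end{equation}
The space $\Q(S)$ is spanned by the differentials with four simple poles, at $\infty,0,1$ and one further point $z_j$. For such a differential the left side of (\ref{pair}) is a non-zero multiple of $\chi(z_j)$. This proves (1).

We have $g_t(\psi_t(z_j))=\varphi_t(z_{j+1})$. So if $\chi=0$ on $S$, the set $\varphi_t(Z)$ is a cycle of $g_t$ up to $O(t^2)$. Since $\la(f)\neq1$, the true cycle is at distance $O(t^2)$ from it. By the chain rule, in local coordinates,
$$\la_t=\la(f)\prod_j\frac{\varphi_t'(z_j)}{\psi_t'(z_j)}+O(t^2).$$
Therefore the derivative of $\log\la_t$ is $\sum_j\chi'(z_j)=\sum\Res(Q\chi)$, and (\ref{pair}) gives (2).
\end{proof}

For a meromorphic quadratic differential $q\neq0$ let $\mu_q=\bar q/|q|$. For a non-constant rational map $F$ define
$$\E(F,q)=\int|q|\left(1-\re\frac{F^*\mu_q}{\mu_q}\right).$$
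The integrand is non-negative, and $\E$ is unchanged by M\"obius changes of coordinate. If $\E(F,q)=0$, then the meromorphic function $F^*q/q$ is positive almost everywhere, so it is a positive constant.

\begin{lemma}\label{mass}
Let $F=f^n$. For $Q\in\P(f)$ and for non-zero $q\in\Q(S)$ we have
$$\E(F,Q)\leq n\big(\|\nabla Q\|+2\pi\log|\la(f)|\big),\qquad \E(F,q)\leq n\|\nabla q\| .$$
\end{lemma}
\begin{proof}
Let $\Omega$ be the complement of the discs of radius $\rho$ around the points $z_j$, in fixed local coordinates. Let $\Omega'=F^{-1}(\Omega)$ and $\mu=\mu_Q$. Since $\int_{\Omega'}Q\,F^*\mu=\int_\Omega\mu\,F_*Q$, we have
$$\int_{\Omega'}\big(|Q|-\re (Q\,F^*\mu)\big)=\left(\int_{\Omega'}|Q|-\int_\Omega|Q|\right)+\re\int_\Omega\mu\,(Q-F_*Q).$$
As $\rho\to0$ the left side tends to $\E(F,Q)$. The last term is at most
$$\|Q-F_*Q\|\leq\sum_{i=0}^{n-1}\|f^i_*\nabla Q\|\leq n\|\nabla Q\| .$$
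The complement of $\Omega'$ has $n$ components around the points $z_j$, which are asymptotically round discs of radius $\rho/|\la(f)|$. Its other components shrink to points near which $|Q|$ is integrable. So the difference in brackets tends to $2\pi n\log|\la(f)|$. For an integrable $q$ the same computation applies, and this difference tends to $0$.
\end{proof}

\subsection{A uniform lower bound}

Lemma \ref{mass} gives $\delta(f)\geq2\pi\log(1/|\la(f)|)$, which says nothing on the unit circle. There we will examine $f^n$ at the smallest scale at which it stops being linear. The next lemma finds that scale.

\begin{lemma}\label{scale}
Let $H_k$ be rational maps of bounded degree with $H_k(0)=0$ and $H_k'(0)=1$. Along a subsequence one of the following holds.
\begin{enumerate}
\item[(a)] The numbers $\tau_k=\lim_{z\to\infty}H_k(z)/z$ are finite and tend to $1$. Moreover $H_k(s_kz)/s_k\to z$ for every sequence $s_k\in\C^*$.
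\item[(b)] There are $r_k>0$ and a rational map $H\neq id$, with $H(0)=0$ and $H'(0)=1$, such that $H_k(r_kz)/r_k\to H$. Moreover $H_k(s_kz)/s_k\to z$ whenever $s_k/r_k\to0$.
\end{enumerate}
The statements about $s_k$ hold along a further subsequence.
\end{lemma}
\begin{proof}
Write
$$H_k(z)=z\,\frac{\prod_i(1-z/a_{i,k})}{\prod_j(1-z/b_{j,k})},\qquad a_{i,k},\,b_{j,k}\in\C^*.$$
We may assume that the numbers of factors do not depend on $k$, and that every ratio $a_{i,k}/b_{j,k}$ converges in $\Ch$. Form as many disjoint pairs $(a_k,b_k)$ of a zero and a pole with $a_k/b_k\to1$ as possible. For such a pair and any $s_k\in\C^*$,
$$\frac{1-s_kz/a_k}{1-s_kz/b_k}=\frac{b_k}{a_k}\cdot\frac{z-a_k/s_k}{z-b_k/s_k}\to1 .$$
If all zeros and poles are paired, (a) follows.

Otherwise let $r_k$ be the least modulus of an unpaired zero or pole. After division by $r_k$, the unpaired zeros and poles converge to points of modulus at least $1$, possibly $\infty$. At least one limit is finite. No finite limit of zeros is also a limit of poles, since otherwise we could form one more pair. So $H_k(r_kz)/r_k\to zR(z)$, with $R$ non-constant and $R(0)=1$. If $s_k/r_k\to0$, every unpaired factor tends to $1$ at scale $s_k$. This is (b).
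\end{proof}

\begin{teor}\label{unif}
For every $\la_0\in\Lambda$ there are a disc $N$ centred at $\la_0$ and a constant $c>0$ such that $\delta(f)\geq c$ for all $f\in Y$ with $\la(f)\in N$.
\end{teor}
\begin{proof}
For $|\la_0|<1$ this follows from Lemma \ref{mass}. Let $|\la_0|=1$, and suppose that the statement fails. Then there are $f_k\in Y$ and $Q_k\in\P(f_k)$ with $\la_k=\la(f_k)\to\la_0$ and $\|\nabla Q_k\|\to0$. Set $F_k=f_k^n$. By Lemma \ref{mass},
\begin{equation}\label{small}
\E(F_k,Q_k)\to0 .
\end{equation}
The cycle has at least two finite points. Choose two of them at minimal Euclidean distance, and move them to $0$ and $1$ by an affine change of coordinate. Then $0$ is the only pole of $Q_k$ in $\{|z|<1\}$, and $1$ is the only pole in $\{|z-1|<1\}$.

\begin{claim}\label{moeb}
Let $0<s_k\leq1$, and suppose that $F_k(s_kz)/s_k\to\Phi$, with $\Phi(0)=0$ and $\Phi'(0)=\la_0$. Then $\Phi$ is a M\"obius transformation. If $s_k\to0$, then $\Phi(z)=\la_0z$.
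\end{claim}
\begin{proof}
The pull-back of $Q_k$ by $z\mapsto s_kz$ has the form $u_k(z)\,dz^2/z^2$. The function $u_k$ is rational of bounded degree, $u_k(0)=1$, and $u_k$ has no pole in $\{|z|<1/s_k\}$. Let
$$t_k=\max_{|z|\leq1/2}|u_k(z)|\geq1 .$$
Write the denominator of $u_k$ as a product of factors $1-z/b$ with $|b|\geq1/s_k$. These denominators converge to a polynomial without zeros in the unit disc, which is $1$ if $s_k\to0$. The numerators of $u_k/t_k$ are then bounded on $\{|z|\leq1/2\}$, so they converge too. Hence $u_k/t_k\to u$, where $u$ is a rational function, holomorphic in the unit disc, with maximum modulus $1$ on $\{|z|\leq 1/2\}$. If $s_k\to0$, then $u$ is a polynomial.

Set $Q=u\,dz^2/z^2$. In the rescaled coordinate, the integrand of $\E(F_k,Q_k)/t_k$ converges almost everywhere to that of $\E(\Phi,Q)$. By (\ref{small}), the bound $t_k\geq1$ and Fatou's Lemma, $\E(\Phi,Q)=0$. So $\Phi^*Q=\kappa Q$ for some constant $\kappa>0$. If $u$ vanishes to order $l\geq0$ at $0$, the leading terms at $0$ give $\kappa=\la_0^l$. As $|\la_0|=1$, we get $\kappa=1$, that is,
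$$\Phi^*Q=Q .$$
It follows that every periodic point of $\Phi$ which is neither a zero nor a pole of $Q$ has multiplier $\pm1$. A rational map of degree at least $2$ has infinitely many repelling cycles, so $\Phi$ has degree $1$.

If $s_k\to0$, then $Q$ has a pole at $\infty$ and none in $\C^*$. The map $\Phi$ permutes the poles of $Q$ and fixes $0$. So it fixes $\infty$, and it is linear.
\end{proof}

\begin{claim}\label{lin}
The maps $F_k$ converge to a M\"obius transformation $\Phi$ with $\Phi(0)=0$ and $\Phi'(0)=\la_0$. Moreover $F_k(s_kz)/s_k\to\la_0z$ whenever $s_k\to0$.
\end{claim}
\begin{proof}
Apply Lemma \ref{scale} to $H_k=F_k/\la_k$. Case (b) with $r_k\to0$ is impossible, since Claim \ref{moeb} with $s_k=r_k$ would give $H=id$. So we are in case (a), or in case (b) with $r_k\to r\in(0,\infty]$. In either case the second assertion holds. The limit $\Phi$ of $F_k$ is $\la_0\,rH(z/r)$ in case (b) with $r<\infty$, and it is $\la_0z$ otherwise. Thus $\Phi(0)=0$ and $\Phi'(0)=\la_0$. By Claim \ref{moeb} with $s_k=1$, it is a M\"obius transformation.
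\end{proof}

The points $0$ and $1$ play symmetric roles, so Claim \ref{lin} also holds in the coordinate $1-z$. Therefore $\Phi$ fixes $0$ and $1$, with multiplier $\la_0$ at both. The multipliers of a M\"obius transformation at two distinct fixed points are reciprocal. Hence $\la_0^2=1$, and so $\la_0=-1$.

It remains to exclude this case. We pass to the coordinate $w=z/(1-z)$, in which our two periodic points are $0$ and $\infty$, and $\Phi(w)=-w$. For every sequence $s_k\in\C^*$ we have, along a subsequence,
\begin{equation}\label{all}
F_k(s_kw)/s_k\to-w .
\end{equation}
Indeed, for $s_k\to0$ and for $s_k\to\infty$ this is Claim \ref{lin} at the two periodic points. For the other sequences it follows from $F_k\to\Phi$.

Let $0<p<n$ be such that $g_k=f_k^p$ maps $0$ to $\infty$. We may assume that $p$ does not depend on $k$. Since $\la_k\neq0$, this pole is simple, and we can write
$$1/g_k(w)=\gamma_kH_k(w),\qquad \gamma_k\in\C^*,\quad H_k(0)=0,\quad H_k'(0)=1 .$$
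Apply Lemma \ref{scale} to these maps $H_k$.

Suppose that case (b) holds. Use the coordinate $w/r_k$ in the source and the coordinate $1/(\gamma_kr_kw)$ in the target. Then $g_k\to H$. By (\ref{all}), in each of the two coordinates $F_k$ tends to $-id$. The maps $f_k^{n-p}$, read from the second coordinate to the first, have a limit $L$. From $f_k^{n-p}\circ g_k=F_k$ we get $L\circ H=-id$, so $H$ has degree $1$. From $g_k\circ F_k=F_k\circ g_k$ we get that $H$ is odd. An odd M\"obius transformation with $H(0)=0$ and $H'(0)=1$ is the identity, which contradicts (b).

So case (a) holds. Then $g_k(w)\sim1/(\gamma_kw)$ as $w\to0$, and $g_k(w)\sim1/(\gamma_k\tau_kw)$ as $w\to\infty$. In particular $g_k$ exchanges $0$ and $\infty$. Hence $n=2p$ and $F_k=g_k^2$, and the multiplier is $\la_k=1/\tau_k$. This tends to $1$, which contradicts $\la_0=-1$.
\end{proof}

\section{The Straightening Theorem}

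We will move the multiplier along a vector field on $Y^\circ$, and measure its speed by the motion of the set $W$. We regard $W(f)$ as a point of $\M_{|W|}$ by listing first the points of $S$, in their order, and then the other critical values, in any locally continuous order. The Teichm\"uller norm does not depend on this last choice. We first check that $f$ cannot degenerate unless $W(f)$ does.

\begin{lemma}\label{comp}
Let $f_k\in Y$, and suppose that $W(f_k)$ converges in $\M_w$. Then a subsequence of $f_k$ converges in $\F$. Moreover, only finitely many $f\in Y$ have a given set $W(f)$.
\end{lemma}
\begin{proof}
Let $W$ be the limit. Choose quasiconformal homeomorphisms $\varphi_k\to id$, with dilatations tending to $1$, which send $W$ to $W(f_k)$. The branched coverings $\varphi_k^{-1}\circ f_k$ have degree $d$ and critical values in $W$. There are finitely many such coverings, up to precomposition with a homeomorphism. So, along a subsequence,
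$$f_k=\varphi_k\circ g\circ\psi_k^{-1},$$
where $g$ is a fixed rational map of degree $d$, and $\psi_k$ is quasiconformal with the same maximal dilatation as $\varphi_k$.

The map $f_k$ sends $\infty,0,1$ into $W(f_k)$. Hence their three preimages under $\psi_k$ lie in the finite set $g^{-1}(W)$, and we may assume that they do not depend on $k$. Then $\psi_k$ converges to a M\"obius transformation $\psi$, and $f_k$ converges uniformly to $g\circ\psi^{-1}$. This map has degree $d$, and it is a polynomial if the $f_k$ are.

If $W(f_k)$ is constant we can take $\varphi_k=id$, and then the subsequence is constant. This gives the last statement.
\end{proof}

\begin{lemma}\label{dense}
For every $\la\in\Lambda$, the set $Y^\circ_\la$ is dense in $Y_\la$.
\end{lemma}
\begin{proof}
Let $f\in Y_\la$ and $Q\in\P(f)$. We first show that $\nabla$ is injective on the space $\Q(S)+\C Q$, which has dimension $|S|-2$. Since $\delta(f)>0$ by Theorem \ref{unif}, the kernel lies in $\Q(S)$. Suppose that $q\in\Q(S)$ is non-zero and $\nabla q=0$. By Lemma \ref{mass}, $(f^n)^*q=\kappa q$ with $\kappa>0$. Comparing norms gives $\kappa=d^n$. If $q$ has order $l\geq-1$ at $z_0$, comparing leading terms gives $\kappa=\la^{l+2}$. This is impossible because $|\la|\leq1$.

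Now let $C$ be an irreducible component of $Y_\la$, so that $\dim C\geq m-1$. Near a general point of $C$, the number $w=|W|$ is constant and the points of $W$ move holomorphically. The resulting map to $\M_w$ is finite-to-one by Lemma \ref{comp}. So we can choose a smooth point $f\in C$ at which it is an immersion.

Let $f_t$ be a holomorphic curve in $C$ with $f_0=f$. Using bump functions, choose $\varphi_t$ as in Lemma \ref{def} with $\varphi_t(W(f))=W(f_t)$. This isotopy lifts through the coverings $f_t$ to an isotopy $\psi_t$, with $\psi_0=id$ and $\varphi_t\circ f=f_t\circ\psi_t$. The points of the cycle are not critical, so $\psi_t$ follows them. It also fixes $I$. Thus $\psi_t=\varphi_t$ on $S$, and $f_t$ is the map $g_t$ of Lemma \ref{def}.

The multiplier is constant along the curve. By Lemma \ref{def}, the velocity of $W(f_t)$ therefore vanishes on $\nabla(\Q(S)+\C Q)$. Hence
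$$m-1\leq\dim C\leq(w-3)-(|S|-2).$$
So $w\geq|S|+m$, and $f$ is regular. The Zariski open set $Y^\circ$ thus meets every component of $Y_\la$, which proves the lemma.
\end{proof}

\begin{teor}\label{flow}
For every $\la_0\in\Lambda$ there are a disc $N$ centred at $\la_0$ and a constant $L$ with the following property. For all $a,b\in N$, the sets $Y^\circ_a$ and $Y^\circ_b$ are complex manifolds, and there is a diffeomorphism between them. It joins each point to its image by a path $f_t$ in $Y^\circ$ along which $W(f_t)$ has length at most $L$.
\end{teor}
\begin{proof}
Take $N$ and $c$ from Theorem \ref{unif}, and shrink $N$ so that its closure avoids $0$ and $1$. Set $Y^\circ_N=Y^\circ\cap\la^{-1}(N)$. For a vector $X$ tangent to $Y^\circ$, write $\|X\|$ for the Teichm\"uller norm of the corresponding velocity of $W$. This is a continuous seminorm on the tangent bundle.

\begin{claim}\label{field}
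There are a constant $C$ and a smooth vector field $X$ on $Y_N^\circ$ such that $d\la(X)=1$ and $\|X\|\leq C$ everywhere.
\end{claim}
\begin{proof}
Let $f\in Y^\circ_N$ and $Q\in\P(f)$. The distance in $\Q(W)$ from $\nabla Q$ to the subspace $\nabla\Q(S)$ is $\delta(f)\geq c$. By the Hahn--Banach Theorem there is $\ell\in\Q(W)^*$ such that
$$\ell=0\mbox{ on }\nabla\Q(S),\qquad \ell(\nabla Q)=-\frac{\pi}{\la(f)},\qquad \|\ell\|\leq\frac{\pi}{c\,|\la(f)|}.$$
A non-zero element of $\Q(W)$ cannot vanish on a disc. So $\ell$ is represented by a bounded Beltrami form $\nu$ supported in a closed disc disjoint from $W$.

Apply Lemma \ref{def} to the homeomorphisms $\varphi_t$ with Beltrami coefficients $t\nu$. The maps $g_t$ belong to $\F$, their critical values move by $\varphi_t$, and so does their cycle to first order. They are normalized by a conjugation of the form $id+O(t^2)$. We obtain a vector $X_f$ tangent to $Y^\circ$ at $f$, with $d\la(X_f)=1$ and $\|X_f\|=\|\ell\|$.

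Choose $C$ greater than $\pi/(c\inf_N|\la|)$. Each $X_f$ extends to a smooth vector field near $f$ with $d\la(X)=1$ and $\|X\|\leq C$. Both conditions are convex, so these local fields can be glued by a partition of unity.
\end{proof}

In particular $\la$ is a submersion on $Y^\circ_N$, and its level sets are complex manifolds. Given $f_0\in Y^\circ_a$, solve
$$\frac{d}{dt}f_t=(b-a)\,X(f_t).$$
Then $\la(f_t)=a+t(b-a)$. As long as $t\leq1$, the path $W(f_t)$ has length at most $L=C\,\mathrm{diam}(N)$.

Suppose that the solution exists on $[0,T)$, with $T\leq1$. By completeness, $W(f_t)$ converges in $\M_{|S|+m}$ as $t\to T$. By Lemma \ref{comp}, $f_t$ converges in $\F$ along a sequence of times tending to $T$. The points of $W$ remain distinct in the limit, and the limiting multiplier lies in $N$. So the limit belongs to $Y^\circ_N$, and the solution extends beyond $T$.

Hence the time one map is defined on all of $Y^\circ_a$. Exchanging $a$ and $b$ gives its inverse.
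\end{proof}

\begin{prop}\label{str}
For $\la_0,\la_1\in\Lambda$ there is $K$ such that every $f\in Y_{\la_0}$ is $K$-equivalent to a map in $Y_{\la_1}$.
\end{prop}
\begin{proof}
Join $\la_0$ to $\la_1$ by a path in $\Lambda$, and cover it by finitely many of the discs of Theorem \ref{flow}. We obtain $L=L(d,n,\la_0,\la_1)$ such that every $f\in Y^\circ_{\la_0}$ is the starting point of a path $f_t$ in $Y^\circ$, ending at some $g\in Y^\circ_{\la_1}$, along which $W(f_t)$ has length at most $L$. Set $K=e^{2L}$.

Choose an isotopy $\varphi_t$ from the identity which follows $W(f_t)$, and such that $\varphi_1$ is $K$-quasiconformal. Lift it to $\psi_t$, with $\psi_0=id$ and $\varphi_t\circ f=f_t\circ\psi_t$. As in Lemma \ref{dense}, $\psi_t=\varphi_t$ on $S$. The lift $\psi_1$ is $K$-quasiconformal too. So $f$ and $g$ are $K$-equivalent.

An arbitrary $f\in Y_{\la_0}$ is a limit of maps $f_k\in Y^\circ_{\la_0}$, by Lemma \ref{dense}. The corresponding $K$-quasiconformal maps $\varphi_k$ and $\psi_k$ fix $\infty,0,1$. So they converge uniformly, along a subsequence, to $K$-quasiconformal maps $\varphi$ and $\psi$ which agree on $S$. Then $\varphi\circ f\circ\psi^{-1}$ is a uniform limit of maps in $Y_{\la_1}$. It belongs to $\F$, and $\varphi(Z)$ is a cycle for it of exact period $n$ and multiplier $\la_1$.
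\end{proof}

\subsection{Irreducibility}

\begin{prop}\label{irr}
For every $\la_0\in\Lambda$, the variety $Y_{\la_0}$ is non-empty and irreducible, of dimension $m-1$. Hence $Per_n(\la_0)$ is an irreducible hypersurface.
\end{prop}
\begin{proof}
Let $N$ be the disc of Theorem \ref{flow}. The set $N\cap\Lambda$ is infinite. So by Proposition \ref{generic} it contains a value $b$ for which $Y_b$ is non-empty and irreducible. By Lemma \ref{dense}, $Y_b^\circ$ is a non-empty Zariski open subset of $Y_b$, and so it is connected.

By Theorem \ref{flow}, $Y^\circ_{\la_0}$ is a non-empty connected complex manifold of dimension $m-1$. It is therefore an irreducible variety. By Lemma \ref{dense} again, it is dense in $Y_{\la_0}$, so $Y_{\la_0}$ is irreducible. Its image $Per_n(\la_0)$ is then irreducible, of the same dimension.
\end{proof}

This completes the proof of the Straightening Theorem.

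\begin{remark}
Since $\Lambda$ is connected, Theorem \ref{flow} shows that the manifolds $Y^\circ_\la$, $\la\in\Lambda$, are all diffeomorphic. For quadratic rational maps and for cubic polynomials they are punctured Riemann surfaces. So the genus of the curve $Y_\la$ is the same for attracting, parabolic and irrationally neutral multipliers in $\Lambda$.
\end{remark}

Finally, irreducibility is an algebraic property, and this carries the result outside the unit disc.

\begin{cor}\label{gal}
For each family $\F$ and each period $n\geq1$, the slice $Per_n(\la)$ is irreducible for all $\la\neq0,1$ outside a finite set of algebraic numbers. All the Galois conjugates of these numbers have modulus greater than $1$. In particular $Per_n(\la)$ is irreducible whenever $\la$ is transcendental, or is an algebraic unit different from $1$.
\end{cor}
\begin{proof}
For $n+|I|<3$ see Examples 1 and 2. Otherwise let $E$ be the set of $\la\neq0,1$ for which $Y_\la$ is empty or reducible. It is finite by Proposition \ref{generic}, and it is disjoint from $\Lambda$ by Proposition \ref{irr}. The variety $Y$ and the multiplier are defined over $\mathbb{Q}$, so $E$ is invariant under all field automorphisms of $\C$. Hence $E$ consists of algebraic numbers, and none of their conjugates lies in the closed unit disc. An algebraic unit always has a conjugate in that disc, because the product of its conjugates is $\pm1$.
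\end{proof}

\end{document}
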